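\documentclass[a4paper,12pt,reqno]{amsart}
\usepackage{amsmath,amssymb}
\newtheorem{theo}{Theorem}[section]
\newtheorem{lem}[theo]{Lemma}
\newtheorem{prop}[theo]{Proposition}
\numberwithin{equation}{section}

\newcommand{\M}{\operatorname{M}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\Var}{\operatorname{Var}}
\newcommand{\Cov}{\operatorname{Cov}}
\newcommand{\diam}{\operatorname{diam}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\E}{\mathbb{E}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\bQ}{\mathbf{Q}}
\newcommand{\la}{\lambda}
\newcommand{\ve}{\varepsilon}
\newcommand{\al}{\alpha}
\newcommand{\be}{\beta}
\newcommand{\ga}{\gamma}

\begin{document}

\title{The two dimensional dimer problem on slabs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The exact solutions of the dimer problem depend on planarity, which is lost as soon as several copies of the square lattice are stacked. We study the dimer coverings of the slabs $\Z^2\times\{1,\dotsc,k\}$, and more generally of the product of the square lattice with any weighted bipartite graph on $k$ vertices. We prove that for every odd $k$ they are in a Coulomb phase. Height differences at distance $R$ have variance of order $\log R$ and satisfy a central limit theorem. Flux correlations along the axes are of exact order $R^{-2}$, the monomer correlation decays as a power of $R$, and double dimer loops occur at all scales.

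The upper bounds hold for every $k$, while the lower bounds can fail when $k$ is even. The proofs use no determinants and no small parameter. They rest on an inequality for products of transfer matrices, and on reversing the orientation of pieces of double dimer loops.
\end{abstract}

\maketitle

\section{Introduction}

The close-packed case of the dimer problem of Fowler and Rushbrooke \cite{FR} was solved on the square lattice by Kasteleyn \cite{Kast} and by Temperley and Fisher \cite{TF}. Their solution led to a detailed picture of what is now called the Coulomb phase. Fisher and Stephenson \cite{FS} found that dimer correlations decay like $R^{-2}$, and predicted that monomer correlations decay like $R^{-1/2}$, which was proved by Dub\'edat \cite{Dub}. Kenyon \cite{Ken} showed that the height function converges to the Gaussian free field.

Ciucu \cite{Ciu} gave another solution, in which the graph is cut into parallel strands and the number of perfect matchings is expressed through the product of their matrices. Like the classical solutions, it works because certain permanents equal determinants. This fails for a slab made of several layers of the square lattice. A slab is still two dimensional, and one would like to know whether the Coulomb phase is a consequence of the dimension or of planarity.

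Giuliani, Renzi and Toninelli \cite{GRT} proved convergence to the Gaussian free field for a class of periodic graphs in which the non-planar edges have sufficiently small weights. Much less is known without a small parameter. Taggi and Wu \cite{TW} proved that on an $L\times L\times k$ torus ($k$ even and at most $\sqrt{\log L}$) the average of the monomer correlation is $O(\sqrt{k/\log L})$; in three dimensions this average stays positive \cite{Tag}, and see \cite{KTW} for long range weights. Heeney, Lis, Ryan and Ueltschi \cite{HLRU} proved a Simon--Lieb inequality for dimers on general graphs. Such an inequality separates exponential from slow decay, but does not decide which of them occurs. For numerical work on two layers see \cite{DPD}.

In this paper we establish the Coulomb phase for all slabs of odd thickness, with arbitrary weights between the layers. For every thickness we also obtain a pointwise power law bound on monomer correlations, in place of the averaged logarithmic bound of \cite{TW}. We keep from \cite{Ciu} the idea of writing the partition function as a product of matrices, but we estimate the product instead of evaluating it.

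Several ingredients are classical. Reflection positivity for dimers goes back to Heilmann and Lieb \cite{HL}, and the chessboard estimate is that of \cite{FILS}. Proposition \ref{pflux} is an exponentiated relative of the double commutator bounds of \cite{DLS}, and we use it in the manner of McBryan and Spencer \cite{MS}. Ding, Huang and Yang \cite{DHY} recently used the McBryan--Spencer method to bound the number of loops crossing an annulus in the classical XY model; Proposition \ref{ptight} has the same purpose, but is proved by an induction on scales. The role of parity comes from the argument of Lieb, Schultz and Mattis \cite{LSM,AL} (see \cite{AN} for a loop version). That argument leaves open the possibility of a crystalline phase. Our estimate on loops excludes it, separately at each scale.

Section 2 contains the definitions and the two main results, Theorems \ref{tall} and \ref{todd}. In Section 3 we bound the fluctuations of the flux. We deduce the decay of monomer correlations in Section 4, and the estimate on double dimer loops in Section 5. Section 6 relates heights to winding numbers. Odd thickness is treated in Section 7, and Section 8 lists what remains open.

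\section{Slab graphs}

Let $H$ be a bipartite graph with $k$ vertices and arbitrary positive edge weights, and let $L\ge8$ be a power of 2. The points of $\T=(\Z/L\Z)^2$ are called {\it sites}. The {\it slab graph} $G$ has vertex set $\T\times V(H)$. It has a {\it lateral} edge of weight 1 between $(x,u)$ and $(x',u)$ whenever $x$ and $x'$ are neighbors, and a copy of $H$ over each site, whose edges we call {\it rungs}. If $H$ is an unweighted path, the perfect matchings of $G$ are the domino tilings of an $L\times L\times k$ box with periodic sides. All distances and diameters are measured in the maximum norm, after projecting to $\T$.

Write $\M(G)$ for the sum of the weights of the perfect matchings of $G$, and set $Z=\M(G)$. Let $\mu$ be a random perfect matching, chosen with probability proportional to its weight. The {\it monomer correlation} of two vertices is
\[
\omega(v,v')=\M(G\setminus\{v,v'\})/Z.
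\]

Let $\ve(u)=\pm1$ be a proper coloring of $H$. Set $\ve(x,u)=(-1)^{x_1+x_2}\ve(u)$, and call a vertex of $G$ black if $\ve=1$ and white otherwise. The number $d=\sum_u\ve(u)$ has the parity of $k$. The {\it flux} from a site $x$ to a neighbor $x'$ is
\[
J(x,x')=\sum_{u}\ve(x,u)\,\mathbf 1\{(x,u)(x',u)\in\mu\}.
\]
A rung covers one vertex of each color, so $\sum_{x'}J(x,x')=(-1)^{x_1+x_2}d$. Hence $J(x,x')-(-1)^{x_1+x_2}d/4$ is antisymmetric and divergence free. After extending $\mu$ periodically, we can therefore define a {\it height function} $h$ on the faces of $\Z^2$, up to an additive constant, by letting it increase by this amount when the edge from $x$ to $x'$ is crossed from right to left. For $k=1$ this is the usual height function. By the definition,
\begin{equation}
h(f+z)-h(f)\in\Z\ \ \text{for } z\in2\Z^2,\qquad h(f+(1,1))-h(f)\in\Z+d/2.
\label{eint}
\end{equation}
The law of $\mu$ is invariant under quarter turns about a site, so all height differences have mean zero. With $e=(1,0)$, the {\it flux correlation} is
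\[
\Gamma(n)=\Cov\bigl(h(f+2e)-h(f),\ h(f+(2n+2)e)-h(f+2ne)\bigr).
\]

Let $\mu'$ be an independent copy of $\mu$. The superposition $\Omega=\mu+\mu'$ consists of doubled edges and of cycles, which we call {\it loops}. Given $\Omega$, each loop is divided between $\mu$ and $\mu'$ in one of two ways, independently and with equal probabilities. Let $\Lambda(r,R)$ be the probability that some loop visits both a given $r\times r$ square of sites and a site at distance at least $R$ from it.

Throughout, $c_0,C_0$ denote positive absolute constants and $c,C$ denote positive constants depending only on $k$. Their values may change from line to line.

\begin{theo}
\label{tall}
The following hold for every slab graph.

$(${\rm a}$)$. If the faces $f,g$ are at distance $R$, $1\le R\le L/8$, then
\[
\Var(h(f)-h(g))\le C_0k(k+\log R).
\]

$(${\rm b}$)$. If the vertices $v,v'$ are at distance $R\ge1$, then $\omega(v,v')\le C_0R^{-c_0/k}$.

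$(${\rm c}$)$. For $1\le r\le R$ we have $\Lambda(r,R)\le e^{C_0k}(r/R)^{c_0/k}$.
\end{theo}

\begin{theo}
\label{todd}
Let $k$ be odd, and let $R$ be an integer with $C\le R\le L/C$.

$(${\rm a}$)$. If the faces $f,g$ are at distance $R$, then
\[
c\log R\le\Var(h(f)-h(g))\le C\log R.
\]
As $R\to\infty$, the ratio of $h(f)-h(g)$ to its standard deviation converges in law to a standard normal variable, uniformly in $L$, $H$, $f$ and $g$.

$(${\rm b}$)$. We have $cR^{-2}\le-\Gamma(R)\le CR^{-2}$.

$(${\rm c}$)$. The maximum of $\omega(v,v')$ over all pairs at distance at least $R$ lies between $cR^{-1}$ and $CR^{-c}$.

$(${\rm d}$)$. For $1\le r\le R$ we have $c\,r/R\le\Lambda(r,R)\le C(r/R)^c$.
\end{theo}

\noindent{\it Remark $1$.} The constants depend neither on $L$ nor on the weights of the rungs. In particular the statements on heights, fluxes and loops hold for every subsequential limit of these measures on $\Z^2\times V(H)$.

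\section{A product of matrices}

Partition $\T$ into $2\times2$ squares, called {\it blocks}, in any one of the four possible ways. For adjacent blocks, let $J(\be,\be')$ be the sum of the fluxes along the two edges from $\be$ to $\be'$. The corners of the blocks form a class of faces modulo $2\Z^2$, and the height difference between two consecutive corners is $\pm J(\be,\be')$.

A {\it field} is an antisymmetric real function $a$ on ordered pairs of adjacent blocks. We write $\langle a,J\rangle=\sum a(\be,\be')J(\be,\be')$ and $\|a\|^2=\sum a(\be,\be')^2$, where each unordered pair is counted once.

\begin{prop}
\label{pflux}
For every field $a$ we have $\E\, e^{\langle a,J\rangle}\le e^{2k\|a\|^2}$.
\end{prop}

We will use H\"older's inequality for traces: for real square matrices,
\begin{equation}
|\Tr(X_1\cdots X_n)|\le\prod_{i=1}^n\|X_i\|_n,\qquad \|X\|_n=\bigl(\Tr(XX^T)^{n/2}\bigr)^{1/n}.
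\label{eholder}
\end{equation}
Recall also that $\|DX\|_n\le\|D\|\,\|X\|_n$, where $\|D\|$ is the operator norm.

\begin{lem}
\label{ltwo}
If $s=e^\al-1$ and $t=e^{-\al}-1$, then the matrix
$\left[\begin{smallmatrix}1&t\\ s&1+st\end{smallmatrix}\right]$
has operator norm at most $e^{\al^2}$.
\end{lem}

\begin{proof} The determinant is 1, so the singular values are $e^{\pm\eta}$ with $\eta\geq0$. Since $st=-(s+t)$, the squares of the entries add up to $2+2(s+t)^2$. Therefore
\[
\sinh\eta=\sqrt2(\cosh\al-1)\le\sqrt2\,(e^{\al^2/2}-1)\le\sinh(\al^2).
\]
The last step follows by integrating $e^{y/2}/\sqrt2\le\cosh y$ over $0\le y\le\al^2$.
\end{proof}

\noindent{\it Proof of Proposition $\ref{pflux}$.} Suppose first that $a$ vanishes on horizontally adjacent blocks. Cut $G$ into $L$ columns, each a copy of the graph $G_0$ lying over a vertical line of sites. For $S,S'\subset V(G_0)$, let $A(S,S')=\M(G_0\setminus(S\cup S'))$ if $S\cap S'=\emptyset$, and let $A(S,S')=0$ otherwise. The sets $S$ and $S'$ record the vertices matched to the left and to the right. The matrix $A$ is symmetric, and $Z=\Tr A^L$.

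Consider the two columns that make up one column of blocks. Let $\mathcal E$ be the set of edges of $G_0$ that join two different blocks; it is a perfect matching of $G_0$. The factor $e^{\langle a,J\rangle}$ gives each $e\in\mathcal E$ a weight $e^{\al_e}$ in the left column. Since the colors are exchanged, it gives $e$ the weight $e^{-\al_e}$ in the right column. Each value of $a$ appears, up to sign, as $k$ of the numbers $\al_e$.

Let $A_\al$ be the matrix of the left column with these weights. Writing $e^{\al_e}=1+(e^{\al_e}-1)$, we get
\[
A_\al(S,S')=\sum_{\mathcal E'}A(S,S'\cup V(\mathcal E'))\prod_{e\in\mathcal E'}(e^{\al_e}-1),
\]
where $\mathcal E'$ runs over the subsets of $\mathcal E$ that have no endpoint in $S'$. Thus $A_\al=AP_\al$, where $P_\al$ is a tensor product over $e\in\mathcal E$ of matrices indexed by the four subsets of $e$. Each factor is the identity matrix with one additional entry $e^{\al_e}-1$, in row $e$ and column $\emptyset$.

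As $A_{-\al}$ is symmetric, the two columns together contribute $ADA$, with $D=P_\al P_{-\al}^T$. Each tensor factor of $D$ is the identity on the two singletons, and is the matrix of Lemma \ref{ltwo} on $\{\emptyset,e\}$. Hence $\|D\|\le\exp\sum_e\al_e^2$. Let $D_1,\dotsc,D_{L/2}$ be these matrices for the successive columns of blocks. Since $T=A^2$ is positive semidefinite, \eqref{eholder} gives
\begin{equation}
Z\,\E\, e^{\langle a,J\rangle}=\Tr(D_1T\cdots D_{L/2}T)\le e^{k\|a\|^2}\Tr T^{L/2}=e^{k\|a\|^2}Z.
\label{eprod}
\end{equation}
The same bound holds if $a$ vanishes on vertically adjacent blocks. A general field is a sum of one of each kind, and the Cauchy--Schwarz inequality finishes the proof. \hfill$\square$

\section{Charges and monomers}

In this section and the next we consider arbitrary pairs $\sigma=(\mu,\mu')$ of sets of edges of $G$, with fluxes $J$ and $J'$ defined by the same formula as before. Orient the edges of $\mu\setminus\mu'$ from black to white, and those of $\mu'\setminus\mu$ from white to black. The {\it charge} of a vertex is its outdegree minus its indegree,
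\[
q(v)=\ve(v)(\deg_\mu v-\deg_{\mu'}v).
\]
The charge of a set of sites is the sum of the charges of the vertices over it. If $\phi$ is a function on blocks and $d\phi(\be,\be')=\phi(\be)-\phi(\be')$, then
\begin{equation}
\langle d\phi,J-J'\rangle=\sum_\be\phi(\be)q(\be).
\label{eparts}
\end{equation}

Let $\ell\le L/2$ be a power of 2. An {\it $\ell$-grid} is a partition of $\T$ into the squares of a translate of the standard array of $\ell\times\ell$ squares, which we call {\it cells}. A {\it weight} on a cell $Q$ is a non-negative function of the restriction of $\sigma$ to the edges having an endpoint over $Q$. The {\it standard weight} $I_Q$ vanishes unless each vertex over $Q$ is covered exactly once by $\mu$ and exactly once by $\mu'$. In that case it is the product of the weights of the rungs over $Q$ in $\mu$ and in $\mu'$.

Given a weight $F_Q$ on each cell, set $\cZ=\sum_\sigma\prod_QF_Q(\sigma)$. If all weights are standard, then $\cZ=Z^2$. A single weight $F$ can be copied to all the cells by repeated reflections in the grid lines, which bisect lateral edges. We call this the {\it reflected array} of $F$, and define $\|F\|_\ell$ by requiring that this array have
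\[
\cZ=Z^2\,\|F\|_\ell^{N},\qquad N=(L/\ell)^2.
\]
Thus $\|I_Q\|_\ell=1$, and mirror images of $F$ have the same norm as $F$. Each reflection exchanges the colors, so it reverses the signs of fluxes and charges.

\begin{lem}[Chessboard estimate \cite{FILS}]
\label{lchess}
We have $\cZ\le Z^2\prod_Q\|F_Q\|_\ell$.
\end{lem}

\begin{proof} Each column of cells defines a matrix $X_i$, whose rows and columns are indexed by the states of the edges crossing its left and right sides. Then $\cZ=\Tr(X_1\cdots X_n)$, where $n=L/\ell$ is even. Reflecting a column transposes its matrix, so $\|X_i\|_n^n$ is the value of $\cZ$ for the array obtained by reflecting column $i$ repeatedly. Apply \eqref{eholder}, and then apply it again to the rows of each of these arrays.
\end{proof}

\begin{lem}
\label{lgauge}
Suppose that the cells are unions of blocks, and that the weights are standard outside a set $\mathcal S$ of cells. Suppose that $d\phi(\be,\be')=0$ whenever $\be$ and $\be'$ both lie in the union of the cells in $\mathcal S$. Then
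\[
\sum_\sigma e^{\sum_\be\phi(\be)q(\be)}\prod_QF_Q(\sigma)\le Z^2\,e^{8k\|d\phi\|^2}\prod_{Q\in\mathcal S}\|F_Q\|_\ell.
\]
\end{lem}

\begin{proof} Assign each pair of adjacent blocks on which $d\phi\neq0$ to a cell outside $\mathcal S$ that contains one of the two. This writes $d\phi=\sum_{Q\notin\mathcal S}a_Q$, with disjoint supports. By \eqref{eparts}, the left hand side is the value of $\cZ$ after $I_Q$ is replaced by $I_Qe^{\langle a_Q,J-J'\rangle}$ for each $Q\notin\mathcal S$.

The reflected array of this weight is the standard array multiplied by $e^{\langle a,J-J'\rangle}$ for a field $a$. A value of $a_Q$ inside $Q$ is repeated $N$ times, up to sign. A value across a side of $Q$ is doubled and repeated $N/2$ times. So $\|a\|^2\le2N\|a_Q\|^2$, and by Proposition \ref{pflux}
\[
\bigl\|I_Qe^{\langle a_Q,J-J'\rangle}\bigr\|_\ell^N=\E\, e^{\langle a,J\rangle}\,\E\, e^{-\langle a,J\rangle}\le e^{8kN\|a_Q\|^2}.
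\]
Now use Lemma \ref{lchess}.
\end{proof}

\begin{lem}
\label{ldecay}
Let a cell $\bQ$ of side $R$ be divided into cells of side $r\ge2$, let $Q$ be one of them, and let $F$ be a weight on $Q$. Extend $F$ to a weight $\tilde F$ on $\bQ$ by using the standard weights on the other small cells.

$(${\rm a}$)$. We have $\|\tilde F\|_R\le\|F\|_r$.

$(${\rm b}$)$. Suppose that the charge of $Q$ has a fixed non-zero value on the support of $F$, that $R\ge64r$, and that $Q$ is at distance at least $R/8$ from the complement of $\bQ$. Then $\|\tilde F\|_R\le(r/R)^{c_0/k}\|F\|_r$.
\end{lem}

\begin{proof} The reflected array of $\tilde F$ is an array on an $r$-grid, with $N=(L/R)^2$ mirror images of $F$ and all other weights standard. Lemma \ref{lchess} gives (a).

For (b), let $\psi(t)$ equal 1 for $t\le r$, equal 0 for $t\ge R/8$, and be linear in $\log t$ in between. On a block at distance $t<R/8$ from a copy of $Q$, set $\phi=\pm\la\psi(t)$, using the sign of the charge of that copy. Elsewhere set $\phi=0$. Then $\|d\phi\|^2\le C_0N\la^2/\log(R/r)$, and $\sum\phi q\ge N\la$ for every $\sigma$ that contributes. Lemma \ref{lgauge} yields
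\[
\|\tilde F\|_R\le\exp\left(-\la+\frac{C_0k\la^2}{\log(R/r)}\right)\|F\|_r.
\]
Take $\la=\log(R/r)/(2C_0k)$.
\end{proof}

\noindent{\it Proof of Theorem $\ref{tall}${\rm(b)}.} Choose the blocks so that $v$ and $v'$ lie over different ones. Let $F_v$ be the standard weight on the block of $v$, except that $v$ is required not to be covered by $\mu$. It has charge $\pm1$. In its reflected array, the vertices missed by $\mu$ form disjoint $2\times2$ squares in one layer. Adding two lateral edges to each square is a weight preserving injection into the perfect matchings of $G$. Hence $\|F_v\|_2\le1$, and likewise $\|F_{v'}\|_2\le1$. Lemma \ref{lchess} gives $\omega(v,v')\le1$, which suffices for $R<512$.

Otherwise let $s$ be the power of 2 with $R/4<s\le R/2$. Take an $s$-grid, refined by the blocks, in which the block of $v$ touches the center of a cell. Then $v'$ lies over another cell, and Lemmas \ref{lchess} and \ref{ldecay} give
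\[
\omega(v,v')\le\|\tilde F_v\|_s\|\tilde F_{v'}\|_s\le(2/s)^{c_0/k}.
\eqno\square
\]

\medskip
\noindent{\it Remark $2$.} Theorem \ref{todd} is false for $k=2$. Let $H$ be an edge of weight $t$. We have $Z\ge t^{L^2}$, and at most $4^{L^2}$ perfect matchings use no rung. By Lemma \ref{lchess} with $\ell=1$, the probability that $\mu$ avoids the rungs over $m$ given sites is at most $(4/t)^m$. For large $t$ the sites without a rung therefore form clusters whose sizes have exponential tails. The flux is confined to these clusters, and the height differences have bounded variance.

\section{Double dimer loops}

Let $Q$ be a cell of side $\ell\ge4$. Its {\it core} is the concentric square of side $\ell/2$. A {\it strand} of $Q$ is a connected component of the graph formed by the edges of $\mu\triangle\mu'$ with both endpoints over $Q$. A strand is {\it long} if it visits both the core and a site adjacent to the complement of $Q$. Let $N_Q$ be the number of long strands. For independent random perfect matchings, set
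\[
b(\ell)=(\ell/L)^2\log\E\prod_Q2^{N_Q},
\]
where the product is over the cells of an $\ell$-grid. The law of $\Omega$ is translation invariant, so the position of the grid does not matter.

\begin{prop}
\label{ptight}
We have $b(\ell)\le C_0k$ for all powers of $2$ with $4\le\ell\le L/2$.
\end{prop}

To prove this we allow the orientation of a loop to reverse at a few vertices. On each long strand choose a vertex, its {\it anchor}, by a rule that depends only on the unoriented strand. The {\it marking weight} $K_Q$ vanishes unless every vertex over $Q$ has $\deg_\mu+\deg_{\mu'}=2$ and every vertex over $Q$ of non-zero charge is an anchor. In that case it is the product of the weights of the rungs, as for $I_Q$. A charged anchor is a source, of charge $2$, or a sink, of charge $-2$.

\begin{lem}
\label{lmark}
We have $\|K_Q\|_\ell\le e^{b(\ell)}$.
\end{lem}

\begin{proof} If $\sigma$ contributes to the reflected array, then $\Omega=\mu+\mu'$ consists of doubled edges and even cycles. Given $\Omega$, there are at most $\prod_Q2^{N_Q}$ choices for the set of charged vertices. Given this set, each loop has at most two admissible orientations, and these determine $\sigma$. On the other hand, $\Omega$ arises from exactly $2^{\#\text{loops}}$ pairs of perfect matchings, of the same weight.
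\end{proof}

We will use the following geometric observation twice. If $\T$ is divided into the squares of an $(\ell/2)$-grid, called {\it tiles}, then each tile is the core of a square of side $\ell$, and these squares form four $\ell$-grids.

\medskip
\noindent{\it Proof of Proposition $\ref{ptight}$.} We will show that
\begin{equation}
b(128\ell)\le\tfrac12b(\ell)+C_0k.
\label{erec}
\end{equation}
Since $b(\ell)\le k\ell^2$ trivially, the proposition follows by induction.

Divide each cell $\bQ$ of a $128\ell$-grid into tiles of side $\ell/2$. A long strand of $\bQ$ visits sites at distances $6\ell,12\ell,\dotsc,30\ell$ from the complement of $\bQ$. Among the five tiles containing these sites, two are the cores of cells $Q,Q'$ of the same $\ell$-grid. These cells are at distance at least $4\ell$ from each other and from the complement of $\bQ$. Call a pair $\pi=(Q,Q')$ with these properties {\it admissible}. There are at most $p=256^4$ admissible pairs in $\bQ$.

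Fix one, and translate it to every large cell. All the translates belong to one $\ell$-grid. Let $n_\pi$ be the total number of long strands of large cells that visit the cores of both members of the pair in their cell. Then $\sum_\bQ N_\bQ\le\sum_\pi n_\pi$. If $N$ is the number of large cells, we claim that for $\la\ge1$
\begin{equation}
\E\, e^{\la n_\pi/2}\le\exp\bigl(N(2b(\ell)+C_0k\la^2)\bigr).
\label{eclaim}
\end{equation}

Put marking weights on all the translates of $Q$ and $Q'$, and standard weights on the other cells of their $\ell$-grid. Let $\phi$ equal $\la$ on the translates of $Q$ and decrease linearly to 0 within distance $\ell$ of them. Then $\phi=0$ on the translates of $Q'$, and $\|d\phi\|^2\le C_0N\la^2$. By Lemmas \ref{lgauge} and \ref{lmark}, the sum on the left hand side of Lemma \ref{lgauge} is at most $Z^2$ times the right hand side of \eqref{eclaim}.

To bound that sum from below, fix $\Omega$. Each strand counted by $n_\pi$ contains a long strand of its $Q$ and a long strand of its $Q'$, and hence a path between two anchors. Choose one such path in each of these strands. The $n_\pi$ paths are disjoint. On each loop $\ga$, choose a direction of travel for which at least half of the paths on $\ga$ run from $Q$ to $Q'$, and let $m_\ga$ be the number of those that do. Thus $\sum_\ga m_\ga\ge n_\pi/2$.

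Orient these $m_\ga$ paths in the direction of travel, and the rest of $\ga$ against it. This puts a source at the start of each of them and a sink at its end, so that $\ga$ contributes $2\la m_\ga$ to $\sum\phi q$. The opposite orientation is also allowed by the weights, and contributes $-2\la m_\ga$. The usual factor 2 for the loop $\ga$ is therefore replaced by at least
\[
2\cosh(2\la m_\ga)\ge2e^{\la m_\ga}.
\]
Summing over $\Omega$ gives the lower bound $Z^2\,\E\, e^{\la n_\pi/2}$, which proves \eqref{eclaim}.

Finally, H\"older's inequality gives
\[
\E\prod_\bQ2^{N_\bQ}\le\max_\pi\E\, e^{pn_\pi}\le\max_\pi\bigl(\E\, e^{4pn_\pi}\bigr)^{1/4}.
\]
Taking $\la=8p$ in \eqref{eclaim} yields \eqref{erec}. \hfill$\square$

\medskip
\noindent{\it Proof of Theorem $\ref{tall}${\rm(c)}.} We may assume that $R\le L/2$, that $R/r$ exceeds a large absolute constant, and, by enlarging the given square, that $r\ge2$ is a power of 2. Let $Q$ be the square of side $2r$ whose core is the given square. Let $s$ be the power of 2 with $R/16<s\le R/8$. Divide $\T$ into tiles of side $s/2$, so that the lower left corner of $Q$ is a corner of a tile. In each of the four resulting $s$-grids, $Q$ satisfies the geometric hypotheses of Lemma \ref{ldecay}(b) inside the cell $\bQ$ that contains it.

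A loop of the kind counted by $\Lambda(r,R)$ contains a long strand of $Q$. It also visits a site at distance $3s$ from the given square, which lies in one of at most $C_0$ tiles. So the loop contains a long strand of the cell $\bQ'$ whose core is that tile, and $\bQ'\ne\bQ$.

Fix $\bQ'$. Let $F$ be the restriction of $K_Q$ to the pairs $\sigma$ that have exactly one charged vertex over $Q$, this being a source. Use the weights $\tilde F$ on $\bQ$ and $K_{\bQ'}$ on $\bQ'$, and standard weights elsewhere. If a loop of $\Omega$ contains long strands of both $Q$ and $\bQ'$, we can orient it with a source at the anchor of the first and a sink at the anchor of the second, and orient each other loop in its two usual ways. The probability that there is such a loop is therefore at most
\[
2\cZ/Z^2\le2\,\|\tilde F\|_s\|K_{\bQ'}\|_s\le2\,(2r/s)^{c_0/k}e^{b(2r)+b(s)},
\]
by Lemmas \ref{lchess}, \ref{ldecay} and \ref{lmark}. Apply Proposition \ref{ptight} and sum over $\bQ'$. \hfill$\square$

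\medskip
From now on $\mu$ and $\mu'$ are again independent random perfect matchings. The following standard lemma converts Theorem \ref{tall}(c) into a decay of correlations.

\begin{lem}
\label{lmix}
Let $U_1,U_2$ be complex functions of $\mu$, bounded by $1$ in absolute value, which depend only on the edge sets $\mathcal E_1,\mathcal E_2$, respectively. Then
\[
|\E\,U_1U_2-\E\,U_1\,\E\,U_2|\le2\,\P(\text{some loop meets both $\mathcal E_1$ and $\mathcal E_2$}).
\]
\end{lem}

\begin{proof} The difference equals $\frac12\E\,(U_1(\mu)-U_1(\mu'))(U_2(\mu)-U_2(\mu'))$. If no loop of $\Omega$ meets both sets, exchanging $\mu$ and $\mu'$ on the loops that meet $\mathcal E_1$ changes the sign of the first factor and preserves the second. So these $\Omega$ contribute zero.
\end{proof}

\section{Heights and winding numbers}

The projection of an oriented loop $\ga$ of diameter at most $L/8$ has a winding number $w_\ga(f)$ around each face $f$. It vanishes outside the bounding box of the projection, which has at most $(\diam\ga)^2$ faces. For $t\le L/8$ set
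\[
\Phi(t)=\E\sum_{\diam\ga\le t}w_\ga(f)^2.
\]
By translation invariance this does not depend on $f$. The next result shows that $\Phi$ determines the variance up to a bounded error.

\begin{prop}
\label{pwind}
Let $f,g$ be faces at distance $R$, $8\le R\le L/8$, and let $\Delta=h(f)-h(g)$. Then
\[
0\le\Var\Delta-\Phi(R/8)\le C,\qquad\Phi(R/4)-\Phi(R/8)\le C.
\]
\end{prop}

For a square $S$ of faces, let $h(S)$ be the average of $h$ over $S$. We write $\|X\|_4=(\E|X|^4)^{1/4}$ for random variables $X$.

\begin{lem}
\label{lavg}
Let $S,S'$ be squares of faces whose sides are even and at least $s$. Suppose that they lie in a rectangle with sides at most $Bs\le L/2$. Then $h(S)-h(S')$ is the average of four variables $\langle a,J\rangle$, one for each partition into blocks, where each $a$ is supported in the rectangle and $\|a\|^2\le C_0B^2$. In particular $\|h(S)-h(S')\|_4\le C_0B\sqrt k$.
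\end{lem}

\begin{proof} Each class of faces modulo $2\Z^2$ makes up a quarter of $S$ and a quarter of $S'$. Fix a class, choose independent uniform faces of this class in $S$ and in $S'$, and join them by steps of length 2, first horizontally and then vertically. The average height difference along this path has the form $\langle a,J\rangle$. Each step is used with probability at most $2/s$, and there are at most $C_0B^2s^2$ possible steps. The moment bound follows from Proposition \ref{pflux}.
\end{proof}

For $j\ge1$, let $S_j(f)$ be the square of side $2^j$ whose lower left face is $f+(2^j,0)$, and let $S_0(f)=\{f\}$. Set $Y_j(f)=h(S_j(f))-h(S_{j+1}(f))$. If $f,g$ are at distance $R$, with $2\le2^n\le R<2^{n+1}$ and $R\le L/8$, then
\begin{equation}
\Delta=\sum_{j=0}^nX_j,\qquad X_j=Y_j(f)-Y_j(g)\ \ (j<n),\qquad X_n=h(S_n(f))-h(S_n(g)).
\label{edec}
\end{equation}
We have $|X_0|\le C_0k$, and $\|X_j\|_4\le C_0\sqrt k$ for $j\geq1$ by Lemma \ref{lavg}. The variable $X_j$ depends only on edges within distance $2^{j+3}$ of $\{f,g\}$. For $1\le j\le n-5$ these edges are also at distance at least $2^{j-1}$ from $\{f,g\}$.

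\medskip
\noindent{\it Proof of Theorem $\ref{tall}${\rm(a)}.} The case $R=1$ is trivial. The smallest rectangles containing $S_j(f)\cup S_{j+1}(f)$, $1\le j<n$, have bounded overlap. So by Lemma \ref{lavg}, $\sum_{j=1}^{n-1}Y_j(f)$ is an average of four variables $\langle a,J\rangle$ with $\|a\|^2\le C_0n$. By Proposition \ref{pflux} its variance is at most $C_0kn$. The same holds for $g$, and the claim follows from \eqref{edec}. \hfill$\square$

\medskip
The flux $J-J'$ is the sum of the unit flows along the oriented loops. Thus, if $X$ is a linear combination of height differences, then $X(\mu)-X(\mu')=\sum_\ga X(\ga)$, where $X(\ga)$ is the same combination computed for the flow along $\ga$. Given $\Omega$, the terms have independent symmetric signs. Hence
\begin{equation}
\E\sum_\ga X(\ga)^2=2\,\E X^2,\qquad\E\Bigl(\sum_\ga X(\ga)^2\Bigr)^2\le16\,\E X^4.
\label{emom}
\end{equation}
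By the Cauchy--Schwarz inequality, for any class $\mathcal C$ of loops,
\begin{equation}
\E\sum_{\ga\in\mathcal C}X(\ga)^2\le4\|X\|_4^2\ \P(X(\ga)\ne0\text{ for some loop }\ga\in\mathcal C)^{1/2}.
\label{eclass}
\end{equation}

\noindent{\it Proof of Proposition $\ref{pwind}$.} Let $\mathcal C$ be the class of loops of diameter greater than $R/8$. If $X_j(\ga)\ne0$, then $\ga$ visits one of two squares of side $2^{j+5}$ around $f$ and $g$. If also $\ga\in\mathcal C$ and $2^{j+5}\le R/32$, then $\ga$ reaches distance $R/32$ from that square. Theorem \ref{tall}(c) and \eqref{eclass} therefore give
\[
\E\sum_{\ga\in\mathcal C}X_j(\ga)^2\le C2^{-c(n-j)},\qquad 0\le j\le n,
\]
the bound being trivial for the boundedly many remaining values of $j$. By \eqref{edec} and the triangle inequality,
\begin{equation}
\E\sum_{\ga\in\mathcal C}\Delta(\ga)^2\le C.
\label elarge
\end{equation}
A loop of diameter at most $R/4$ cannot wind around both $f$ and $g$, so for such a loop $\Delta(\ga)^2=w_\ga(f)^2+w_\ga(g)^2$. By \eqref{emom}, the left hand side of the last display equals $2\Var\Delta-2\Phi(R/8)$. It is also at least $2\Phi(R/4)-2\Phi(R/8)$. \hfill$\square$

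\section{Slabs of odd thickness}

In this section $k$ is odd. All the lower bounds in Theorem \ref{todd} come from the following statement.

\begin{prop}
\label{plower}
We have
\begin{align}
\Phi(t')-\Phi(t)&\ge c\log(t'/t)-C,&&1\le t\le t'\le L/C,
\label{elow}\\
\Lambda(R,8R)&\ge c,&&C\le R\le L/C.
\label{ecross}
\end{align}
\end{prop}

Parity enters only through the next lemma.

\begin{lem}
\label{lparity}
There is an even integer $B$, depending only on $k$, with the following property. If $S$ is a square of faces of even side $s$, $C\le s\le L/C$, and $S'=S+(Bs,0)$, then
\[
\E\,(h(S)-h(S'))^2\ge\frac1{4\pi^2}.
\]
\end{lem}

\begin{proof} Let $f$ be the lower left face of $S$, and set
\[
U=\exp\bigl(2\pi i(h(S)-h(f))\bigr).
\]
This depends only on the edges that separate two faces of $S$. The translation $\tau=(1,1)$ preserves the colors, so the corresponding variable $U^\tau$ for $S+\tau$ has the same law as $U$. Since $d$ is odd, \eqref{eint} shows that
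\[
U^\tau=-Ue^{2\pi i\delta},\qquad\delta=h(S+\tau)-h(S).
\]
Thus $2\,\E U=\E\,U(1-e^{2\pi i\delta})$, and $|\E U|\le\pi\,\E|\delta|$. Now $\delta$ is $s^{-2}$ times a sum of $2s-1$ height differences at distance at most $s$. By Theorem \ref{tall}(a), $\E|\delta|\le Cs^{-1}\sqrt{\log s}$. So $|\E U|\le1/2$ when $s\ge C$.

The corresponding variable $U'$ for $S'$ also has the law of $U$. By Lemma \ref{lmix} and Theorem \ref{tall}(c),
\[
|\E\,U\overline{U'}|\le\tfrac14+2\Lambda(s+1,(B-2)s)\le\tfrac12
\]
if $B$ is large enough. By \eqref{eint}, $U\overline{U'}=e^{2\pi iX}$ with $X=h(S)-h(S')$. Hence $\frac12\ge\E\cos2\pi X\ge1-2\pi^2\,\E X^2$.
\end{proof}

\noindent{\it Proof of Proposition $\ref{plower}$.} Let $s$ be a power of 2, and let $X=h(S)-h(S')$ be as in Lemma \ref{lparity}. Then $\E\sum_\ga X(\ga)^2>1/20$ by \eqref{emom}, and $\|X\|_4\le C$ by Lemma \ref{lavg}. Let $B'$ be a large power of 2, depending only on $k$, and assume $B'\le s\le L/(64B')$.

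If $X(\ga)\ne0$, then $\ga$ visits a fixed square of side $(B+2)s$. By \eqref{eclass} and Theorem \ref{tall}(c), the loops of diameter greater than $B's$ contribute at most $1/80$ to $\E\sum_\ga X(\ga)^2$, provided that $B'$ is large.

If $\diam\ga\le t\le B's$, then $w_\ga$ is supported on at most $t^2$ faces. The Cauchy--Schwarz inequality gives
\begin{equation}
X(\ga)^2\le\frac{2\min(1,t^2/s^2)}{s^2}\sum_{f\in S\cup S'}w_\ga(f)^2.
\label{esmall}
\end{equation}
For $t$ a power of 2, the loops of diameter in $(t/2,t]$ thus contribute at most $4(t/s)^2(\Phi(t)-\Phi(t/2))$. This is at most $C(t/s)^2$, by Proposition \ref{pwind} (and Theorem \ref{tall}(a) when $t=1$). So the loops of diameter at most $s/B'$ contribute at most $C/B'^2$, which is at most $1/80$ for large $B'$.

It follows that the loops of diameter in $(s/B',B's]$ contribute at least $1/40$. By \eqref{esmall},
\[
\Phi(B's)-\Phi(s/B')\ge1/160
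\]
for all powers of 2 with $C\le s\le L/C$. As $\Phi$ is non-decreasing, this implies \eqref{elow}.

By \eqref{eclass} it also follows that, with probability at least $c$, some loop of diameter greater than $s/B'$ visits the above square of side $(B+2)s$. Choose $s$ so that $20R\le s/B'\le40R$, and cover that square by at most $C$ squares of side $R$. A loop of diameter greater than $20R$ that visits one of them reaches distance $8R$ from it. This proves \eqref{ecross}. \hfill$\square$

\medskip
\noindent{\it Proof of Theorem $\ref{todd}$.} $(${\rm a}$)$. The bounds on the variance follow from Theorem \ref{tall}(a), Proposition \ref{pwind} and \eqref{elow}.

For the central limit theorem we apply Bernstein's blocking method to \eqref{edec}. The terms $X_0$ and $X_{n-4},\dotsc,X_n$ are bounded in $L^4$, while $\Var\Delta\ge cn$, so they can be discarded. For $i<j\le n-5$, the location of the edges involved and Theorem \ref{tall}(c) show the following: the probability that a loop meets both an edge on which $X_1,\dotsc,X_i$ depend and an edge on which $X_j,\dotsc,X_{n-5}$ depend is at most $C2^{-c(j-i)}$. Since $2\Cov(X_i,X_j)=\E\sum_\ga X_i(\ga)X_j(\ga)$, H\"older's inequality and \eqref{emom} give
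\[
|\Cov(X_i,X_j)|\le C2^{-c|i-j|}.
\]

Divide the indices into groups of length $p=\lceil n^{1/4}\rceil$, separated by gaps of length $p'=\lceil n^{1/8}\rceil$. The gaps and the last incomplete group together have variance $O(np'/p+p)=o(n)$. By Lemma \ref{lmix}, the joint characteristic function of the sums over the groups differs from the product of their characteristic functions by $O(n2^{-cp'})=o(1)$. The variances of these sums add up to $\Var\Delta+o(n)$, and their fourth moments add up to $O(np^3)=o(n^2)$. Lyapunov's theorem completes the proof.

\medskip
$(${\rm b}$)$. Put $m=L/2$. The two increments in the definition of $\Gamma(n)$ are the vertical fluxes between corresponding blocks in two columns of blocks that are $n$ apart. Differentiate the equality in \eqref{eprod} at $a=0$ with respect to the two corresponding values of $a$. This gives
\[
Z\,\Gamma(n)=\Tr(\xi T^n\xi T^{m-n}),\qquad 1\le n<m,
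\]
where $\xi$ is a derivative of $P_\al P_{-\al}^T$ at $\al=0$, and is therefore antisymmetric. In an orthonormal eigenbasis of $T$, with eigenvalues $t_i\ge0$, we get
\[
-Z\,\Gamma(n)=\sum_{i,j}\xi_{ij}^2\,t_j^nt_i^{m-n}.
\]
So $-\Gamma$ is non-negative, convex, and symmetric about $m/2$. In particular it is non-increasing for $1\le n\le m/2$.

Let $V(n)=\Var(h(f+2ne)-h(f))$ and $\rho(n)=V(n+1)-V(n)$. Then $\rho(n)-\rho(n-1)=2\Gamma(n)$, so $\rho$ is non-increasing. By Proposition \ref{pwind} and \eqref{elow}, there is an integer $B_1$ depending only on $k$ such that, for $4\le n\le L/C$,
\[
|V(2n)-V(n)|\le C,\qquad V(B_1n)-V(n)\ge1.
\]
As $n\rho(2n)\le V(2n)-V(n)\le n\rho(n)$, the first inequality implies $|\rho(n)|\le C/n$. Hence
\[
2n|\Gamma(2n)|\le\rho(n)-\rho(2n)\le C/n,
\]
which gives the upper bound. The second inequality implies $\rho(n)\ge1/(B_1n)$. Choose $B_2$, depending only on $k$, so that $\rho(B_2n)\le1/(2B_1n)$. Then
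\[
2B_2n|\Gamma(n)|\ge\rho(n)-\rho(B_2n)\ge1/(2B_1n),
\]
which gives the lower bound.

\medskip
$(${\rm c}$)$. The upper bound is Theorem \ref{tall}(b). Let $vw$ and $v'w'$ be disjoint lateral edges, with $v,v'$ black. If they lie on one loop of $\Omega$, deleting them leaves two paths. These paths join either $v$ to $w'$ and $w$ to $v'$, with odd lengths, or $v$ to $v'$ and $w$ to $w'$, with even lengths. In both cases they can be divided in exactly one way between a perfect matching of $G\setminus\{v,w'\}$ and one of $G\setminus\{v',w\}$. Each other loop can be divided in two ways. Therefore
\begin{equation}
\P(\text{$vw$ and $v'w'$ lie on one loop})\le2\,\omega(v,w')\,\omega(v',w).
\label{epair}
\end{equation}
A loop counted by $\Lambda(R,8R)$ has at least $R$ lateral edges within distance $R$ of the given square, and at least $R$ lateral edges at distance between $4R$ and $5R$ from it. By \eqref{ecross}, the sum of the left hand side of \eqref{epair} over all pairs of edges in these two regions is at least $cR^2$. There are at most $CR^4$ such pairs. So $\omega\ge c/R$ for some two vertices at distance at least $3R$.

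\medskip
$(${\rm d}$)$. The upper bound is Theorem \ref{tall}(c). The sites at distance $4R$ from an $R\times R$ square can be covered by $C_0R/r$ squares of side $r$, all at distance at least $3R$ from it. A loop counted by $\Lambda(R,8R)$ visits one of them. Thus $\Lambda(R,8R)\le C_0(R/r)\Lambda(r,R)$, and \eqref{ecross} applies. \hfill$\square$

\section{Concluding remarks}

We have shown that the logarithmic height fluctuations, the inverse square flux correlations and the polynomial monomer correlations of the square lattice persist on every slab of odd thickness. Planarity was replaced by two families of reflections, and by the half-integer shift in \eqref{eint}.

Our estimates are up to constants. They do not give the monomer exponent, or the limit of the ratio between the variance and $\log R$, and we have not proved convergence of the whole height function to the Gaussian free field. The requirement that $L$ be a power of 2 comes from the use of grids of all dyadic sizes. For even $k$, Remark 2 shows that the answer depends on $H$. We expect thick unweighted slabs of even thickness to be in a Coulomb phase as well, but a proof would need a substitute for Lemma \ref{lparity}. The rest of the proof of Theorem \ref{todd} would then apply without change.

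\end{document}
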